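\documentclass[a4paper,12pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Fg}{\mathfrak{g}}
\newcommand{\Fa}{\mathfrak{a}}
\newcommand{\Fb}{\mathfrak{b}}
\newcommand{\Fc}{\mathfrak{c}}
\newcommand{\Fd}{\mathfrak{d}}
\newcommand{\Fl}{\mathfrak{l}}
\newcommand{\Fn}{\mathfrak{n}}
\newcommand{\Fs}{\mathfrak{s}}
\newcommand{\Ft}{\mathfrak{t}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\ad}{\mathop{\rm ad}\nolimits}
\newcommand{\Der}{\mathop{\rm Der}\nolimits}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\rat}{\mathrm{rat}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\ba}[1]{\overline{#1}}
\newcommand{\ti}[1]{\widetilde{#1}}
\newcommand{\ha}[1]{\widehat{#1}}

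\numberwithin{equation}{subsection}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}{Claim}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{eg}[thm]{Example}

\begin{document}

\title{\Large\bf Classification of regular geometric crystals \\
for an affine Lie algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Fg$ be an affine Lie algebra of arbitrary type, and let $X$ be a
finite-dimensional geometric crystal for $\Fg$ that is regular. Regularity is
a condition on pairs of nodes of the Dynkin diagram; it holds whenever the
rank two restrictions of $X$ come from unipotent crystals. First, we prove
that $X$ has a unique Lax operator, and that this operator is rational in the
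spectral parameter. Second, we prove that the simple regular geometric
crystals admitting a decoration are classified by Drinfeld polynomials, and
that each of them factors uniquely into fundamental ones. This is the analogue
for geometric crystals of Kashiwara's conjecture that every good crystal is a
tensor product of Kirillov-Reshetikhin crystals. We also classify the simple
regular geometric crystals without assuming a decoration. In each untwisted
type, some of them are not induced from any unipotent crystal.
\end{abstract}

\section{Introduction.}

Let $\Fg$ be an affine Lie algebra, and $\lambda=\sum_{i} m_{i}\varpi_{i}$ a
level-zero dominant integral weight. Naito and Sagaki \cite{NS2} showed that
the crystal $\BB(\lambda)$ of Lakshmibai-Seshadri paths of shape $\lambda$ can
be rebuilt from its finite quotient $\BB(\lambda)_{\cl}$. This quotient is
simple in the sense of \cite{AK}, and by \cite{NS1} it is the tensor product of
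the fundamental crystals $\BB(\varpi_{i})_{\cl}$, taken $m_{i}$ times each.
Behind these results lies a classification problem: must every simple
level-zero object be such a product? Kashiwara \cite{Kas} conjectured that the
crystal of a good module is always a tensor product of Kirillov-Reshetikhin
crystals; see \cite{BST} for a combinatorial version in type $A$. Ideally one
would assume only conditions in rank two, as one can for highest weight
crystals \cite{KMN}. In this paper we solve the problem, in that form and in
all affine types, for geometric crystals.

Geometric crystals are the birational counterparts of crystals. They were
introduced by Berenstein and Kazhdan \cite{BK1}, and extended to Kac-Moody
algebras by Nakashima \cite{N}. A positive geometric crystal yields a crystal
by ultra-discretization, and a function called a decoration \cite{BK2} then
cuts out the part on which $\ve_{i}$ and $\vp_{i}$ measure string lengths.
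Kashiwara, Nakashima and Okado \cite{KNO1}, \cite{KNO2} constructed affine
geometric crystals attached to the first node in nonexceptional types, and
tropical $R$ maps for most of them. Decorated examples lifting
Kirillov-Reshetikhin crystals were found by Frieden \cite{Fr} in type $A$, and
by Okado \cite{O} for cominuscule nodes. In several of these constructions the
main tool is a matrix depending on a spectral parameter, which is supplied case
by case (see \cite{KOTY}, \cite{KNO2}, \cite{LP}). We know of no earlier
result saying which affine geometric crystals exist.

We now state what is proved here. The bare axioms are too loose for a
classification: $\ve_{i}$ can be multiplied by any $e_{i}$-invariant function,
and a product of geometric crystals need not be one
\cite[Remark~2.21]{BK2}. So, as for ordinary crystals, we impose a condition in
rank two, which we call regularity (Definition~\ref{dfn:reg}). We call a
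geometric crystal simple if it has no nonconstant invariant function and no
proper quotient. Our first result (Theorem~\ref{thm:lax}) is that every regular
geometric crystal $X$ has a unique Lax operator. Thus the matrix mentioned
above always exists. Its rationality in the spectral parameter $z$ is forced
by $\dim X<\infty$. In general the Lax operator also substitutes $qz+a$ for
$z$, and the simple regular geometric crystals are classified by double cosets
of such operators.

Our second result (Theorem~\ref{thm:main}) is that the simple regular geometric
crystals with a decoration are in bijection with the nontrivial tuples of
Drinfeld polynomials, the data that classify the finite-dimensional simple
modules over a quantum affine algebra. The product of crystals corresponds to
the product of polynomials. Hence every such crystal is a product of
fundamental ones, uniquely up to order (Corollary~\ref{cor:fact}). Without a
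decoration, a crystal with $a=0$ acquires just one further factor, a Schubert
cell. The case $a \ne 0$ occurs exactly in the untwisted types, and gives
crystals that are unipotent on every proper subdiagram but not on the whole
diagram (Proposition~\ref{prop:app}). Our results concern geometric crystals
only: we do not study positive structures, and we do not prove Kashiwara's
conjecture for modules.

Some ingredients have close predecessors. Lemma~\ref{lem:coh} is a variant of
the computation of the cohomology of a nilpotent affine subalgebra with loop
coefficients, due to Feigin and Fialowski (see \cite{Fi}). Meromorphic loops
and coweight-valued divisors describe finite-dimensional symplectic leaves of
loop groups \cite{HM}, \cite{EP}; there the loop group is given in advance,
whereas here it has to be produced from the crystal. For untwisted $\Fg$, our
fundamental crystals and their decorations are essentially the varieties and
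functions by which Heinloth, Ng\^o and Yun \cite{HNY} define Kloosterman
sheaves. Claim~\ref{c:zero} below is a Lie algebra version of the intertwining
property of affine generic characters \cite{GR}.

Section~\ref{sec:pre} collects notation and definitions.
Section~\ref{sec:lax} constructs the Lax operator and derives the
classification by double cosets. Section~\ref{sec:dec} treats decorated
crystals, and the Appendix treats the remaining ones.

\section{Preliminaries.}
\label{sec:pre}

\subsection{The principal realization of an affine Lie algebra.}

We work over $\BC$. Let $\Fg$ be the affine Lie algebra of type $X_{N}^{(k)}$,
with Cartan matrix $(a_{ij})_{i,j \in I}$, null root
$\delta=\sum_{i} a_{i}\alpha_{i}$ and Weyl group $W$. Put $h=\sum_{i} a_{i}$,
$m=kh$ and $\zeta=e^{2\pi\sqrt{-1}/m}$. Let $\Fa$ be the simple Lie algebra of
type $X_{N}$, with adjoint group $G$ and Killing form $\kappa$. We use the
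following facts from \cite[Chapter~8, Theorem~9.11, \S\S14.2--14.3]{Kac}.
There is an automorphism $\sigma$ of $\Fa$ of order $m$, with
$\zeta^{j}$-eigenspaces $\Fa_{j}$, such that
\begin{equation*}
L=\bigoplus_{j \in \BZ} L_{j}, \qquad L_{j}=\Fa_{j}u^{j},
\end{equation*}
is the quotient of $[\Fg,\Fg]$ by its center. The Chevalley generators $E_{i}$
and $F_{i}$ form bases of $L_{1}$ and $L_{-1}$. The $H_{i}=[E_{i},F_{i}]$ span
$\Fa_{0}$, whose centralizer in $\Fa$ is a Cartan subalgebra. The Lie algebra
$\Fn=\bigoplus_{j>0}L_{j}$ is presented by the generators $E_{i}$ and the Serre
relations. Finally, $u\sum_{i} c_{i}F_{i} \in \Fa_{-1}$ is regular semisimple
in $\Fa$ whenever all $c_{i} \ne 0$.

Put $z=u^{m}$, so that $\Fn$ is a free $\BC[z]$-module of finite rank. A
superscript $\sigma$ selects the loops with $x(\zeta u)=\sigma x(u)$ in $\Fa$,
or with $g(\zeta u)=\sigma g(u)\sigma^{-1}$ in $G$. The torus
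$T=(\BC^{\times})^{I}$ acts on $L$ by $tE_{i}=t_{i}E_{i}$ and
$tF_{i}=t_{i}^{-1}F_{i}$. Its subtorus
$T_{0}=\{t \mid \prod_{i} t_{i}^{a_{i}}=1\}$ is the torus of $G$ with Lie
algebra $\Fa_{0}$. The element $\rho_{r}=(r,\dots,r)$ acts as the rotation
$u \mapsto ru$, and every element of $T$ lies in $T_{0}\rho_{r}$ for some $r$.

Let $\langle x,y \rangle$ be the coefficient of $u^{0}$ in $\kappa(x,y)$. Let
$\chi:\Fn \to \BC$ be the character with $\chi(E_{i})=1$ for all $i$, and
define $\Lambda \in L_{-1}$ by $\chi=\langle \Lambda,\cdot\,\rangle$. Then
$\ba{\Lambda}=u\Lambda \in \Fa_{-1}$ is regular semisimple. Set
\begin{equation*}
Z=\bigl\{\tau \in G^{\sigma} \mid \tau\ba{\Lambda}=\ba{\Lambda}\bigr\}.
\end{equation*}

\begin{lem} \label{lem:inv}
Some $G$-invariant polynomial of degree $h$ on $\Fa$ does not vanish at
$\ba{\Lambda}$. Moreover, $G^{\sigma}=T_{0}Z$.
\end{lem}

\begin{proof}
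As $\ba{\Lambda}$ is not nilpotent, some basic invariant does not vanish on it.
The restriction of this invariant to $\Fa_{-1}=\{u\sum c_{i}F_{i}\}$ is
$T_{0}$-invariant, hence a multiple of a power of $\prod c_{i}^{a_{i}}$. So its
degree is a multiple of $h$. The degree is at most the Coxeter number of $\Fa$,
which is less than $2h$ in every type; hence it is $h$. If $w \in G^{\sigma}$,
then $\prod c_{i}^{a_{i}}$ has the same nonzero value at $w\ba{\Lambda}$ and at
$\ba{\Lambda}$. Therefore $w\ba{\Lambda} \in T_{0}\ba{\Lambda}$.
\end{proof}

\subsection{The extended Borel group.}

Let $\Fd=L \rtimes \BC[z,z^{-1}]\,u\partial_{u}$, a graded Lie algebra of
derivations of $L$. Note that $\Fd_{0}$ is the Lie algebra of $T$ and
$\Fd_{-1}=L_{-1}$. For a field $K \supset \BC$, a subscript $K$ denotes
extension of scalars, and a hat denotes the completion that allows infinitely
many terms of negative degree. Let $\Fl_{K} \subset \ha{L}_{K}$ be the
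$K(z)$-span of $L$, and $\Fl=\Fl_{\BC}$. We define a group of automorphisms of
$\ha{L}_{K}$ by
\begin{equation*}
B(K)=\bigl\{\exp(Y)\,t \mid Y \in (\ha{\Fd}_{K})_{<0},\ t \in T(K)\bigr\}.
\end{equation*}
For $b=\exp(Y)t$, let $\gamma_{i}(b)=t_{i}$, and let $\ve_{i}(b)$ be the
coefficient of $F_{i}$ in $Y$. The $t_{i}$ and the coordinates of $Y$ are
called the coefficients of $b$. Each $b \in B(K)$ is semilinear: there is a
series $\vp_{b} \in K^{\times}z+K[[z^{-1}]]$ such that
\begin{equation*}
b\bigl(f(z)x\bigr)=f(\vp_{b})\,b(x) \qquad
\text{for $f \in K((z^{-1}))$ and $x \in \ha{L}_{K}$}.
\end{equation*}
We have $\vp_{b} \in K^{\times}z$ if and only if $Y \in \ha{L}_{K}$. Let
$B_{0} \subset B(\BC)$ be the group of all $g \in G(\BC[[u^{-1}]])^{\sigma}$
with $g(\infty) \in T_{0}$. Then the $b \in B(\BC)$ with
$\vp_{b} \in \BC^{\times}z$ are the elements of the cosets $B_{0}\rho_{r}$.

Put $x_{i}(s)=\exp(sE_{i})$ and $y_{i}(s)=\exp(sF_{i})$. For $J \subsetneq I$,
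let $G_{J}$ be the reductive group generated by $T$ and the $x_{j}(s)$,
$y_{j}(s)$ with $j \in J$. Let $U_{J}$ be its positive maximal unipotent
subgroup and $B_{J}$ its negative Borel subgroup. Then
$B=R_{J} \rtimes B_{J}$, where $R_{J}$ comes from the weight spaces of
$\Fd_{<0}$ with weights outside $\sum_{j \in J}\BZ\alpha_{j}$, and $G_{J}$
normalizes $R_{J}$. Taking $J=\{i\}$ and computing in $SL_{2}$, we obtain the
following.

\begin{lem} \label{lem:move}
Let $b \in B(K)$ and $s \in K$, with $c:=1+s\ve_{i}(b) \ne 0$. Then
\begin{equation} \label{eq:move}
b^{\prime}=x_{i}(s)\,b\,x_{i}\bigl(-s/(c\,\gamma_{i}(b))\bigr)
\end{equation}
lies in $B(K)$, and $\ve_{i}(b^{\prime})=c^{-1}\ve_{i}(b)$,
$\gamma_{j}(b^{\prime})=c^{a_{ij}}\gamma_{j}(b)$. For $K=\BC$, the move
$b \mapsto b^{\prime}$ preserves $B_{0}$.
\end{lem}

Let $U=\{g \in G(\BC[u])^{\sigma} \mid g(0)=1\}$. This group contains the
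$x_{i}(s)$ and is normalized by $Z$. We have
\begin{equation} \label{eq:BU}
B(\BC) \cap UZ=\{1\}.
\end{equation}
Indeed, elements of $B(\BC)$ do not raise degrees, and elements of $UZ$ do not
lower them. So an element of the intersection lies in $T \cap Z$. It fixes
$\Lambda$, and is therefore trivial.

\subsection{Geometric crystals.}

\begin{dfn}[{\cite{BK1}, \cite[Section~2.2]{KNO2}}]
A geometric crystal is an irreducible (finite-dimensional) variety $X$, with
nonzero rational functions $\gamma_{i}$, $\ve_{i}$ and rational
$\BC^{\times}$-actions $(c,x) \mapsto e_{i}^{c}(x)$ for $i \in I$, such that
\begin{equation*}
\gamma_{j}(e_{i}^{c}(x))=c^{a_{ij}}\gamma_{j}(x), \qquad
\ve_{i}(e_{i}^{c}(x))=c^{-1}\ve_{i}(x),
\end{equation*}
and such that $e_{i}$, $e_{j}$ satisfy the Verma relation whenever
$a_{ij}a_{ji} \le 3$. An isomorphism is a birational map respecting these data.
A decoration \cite{BK2} is a rational function $\Phi$ on $X$ such that
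\begin{equation} \label{eq:dec}
\Phi(e_{i}^{c}(x))=\Phi(x)+\frac{c-1}{\ve_{i}(x)}
 +\frac{c^{-1}-1}{\ve_{i}(x)\gamma_{i}(x)} \qquad \text{for all $i \in I$}.
\end{equation}
\end{dfn}

Let $\xi_{i}$ be the vector field $\ve_{i}\,\frac{d}{dc}e_{i}^{c}|_{c=1}$,
viewed as a derivation of $\BC(X)$. Its flow is
$s \mapsto e_{i}^{1+s\ve_{i}(x)}(x)$, and
\begin{equation} \label{eq:xi}
\xi_{i}\gamma_{j}=a_{ij}\,\ve_{i}\gamma_{j}.
\end{equation}
For $J \subsetneq I$, we say that $X$ is unipotent on $J$ if its restriction to
$J$ is induced from a unipotent crystal. This means that the flows of the
$\xi_{j}$, $j \in J$, are the $x_{j}(s)$ of a rational $U_{J}$-action, and that
some rational map $X \dashrightarrow B_{J}$ preserves $\gamma_{j}$, $\ve_{j}$
for $j \in J$ and turns these flows into the moves \eqref{eq:move}. Such data
always imply the Verma relations for pairs in $J$ \cite[Theorem~3.8]{BK1}.

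The product $X \times X^{\prime}$ is defined by
$\gamma_{i}(x,x^{\prime})=\gamma_{i}(x)\gamma_{i}(x^{\prime})$ and
\begin{gather*}
\ve_{i}(x,x^{\prime})=\ve_{i}(x)+\frac{\ve_{i}(x^{\prime})}{\gamma_{i}(x)},
\qquad
e_{i}^{c}(x,x^{\prime})=\bigl(e_{i}^{c_{1}}(x),\,
 e_{i}^{c/c_{1}}(x^{\prime})\bigr), \\
\text{where} \quad
c_{1}=\frac{c\,\ve_{i}(x)\gamma_{i}(x)+\ve_{i}(x^{\prime})}
 {\ve_{i}(x)\gamma_{i}(x)+\ve_{i}(x^{\prime})}.
\end{gather*}
These are the formulas obtained by applying Lemma~\ref{lem:move} to a product
of two elements of $B$, one factor at a time.

\subsection{Regular and simple geometric crystals.}

\begin{dfn} \label{dfn:reg}
Let $X$ be a geometric crystal and $K=\BC(X)$. We call $X$ regular if the
elements
\begin{equation*}
\nabla_{i}=\gamma_{i}^{-1}E_{i}-\xi_{i} \ \in\ \Fn_{K} \rtimes \Der_{\BC}(K)
\end{equation*}
satisfy $(\ad \nabla_{i})^{1-a_{ij}}\nabla_{j}=0$ for all $i \ne j$.
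\end{dfn}

Each of these relations involves only the restriction of $X$ to two nodes.

\begin{lem} \label{lem:uni}
Assume $\# I \ge 3$. If $X$ is unipotent on every $J$ with $\# J=2$, then $X$
is regular.
\end{lem}

\begin{proof}
Since $U_{J}$ acts on $X$, the $-\xi_{j}$ for $j \in J$ satisfy the Serre
relations. They commute with the $E_{j}$, so the $E_{j}-\xi_{j}$ satisfy these
relations too. Let $b_{J}$ be the map to $B_{J}$. Differentiating
\eqref{eq:move} at $s=0$ gives $b_{J}^{-1}(E_{j}-\xi_{j})b_{J}=\nabla_{j}$.
\end{proof}

\begin{dfn}
A geometric crystal $X$ is simple if
\begin{itemize}
\item[(S1)] every rational function killed by all the $\xi_{i}$ is constant;
\item[(S2)] the smallest subfield $K_{0} \subset \BC(X)$ that contains $\BC$
and all $\gamma_{i}$, $\ve_{i}$, and is stable under all $\xi_{i}$, is $\BC(X)$.
\end{itemize}
\end{dfn}

\begin{rem} \label{rem:simple}
For $\psi \in K_{0}$, the function $\psi(e_{i}^{1+s\ve_{i}}(x))$ is rational in
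$s$ and has Taylor coefficients in $K_{0}$; hence it lies in $K_{0}(s)$. So
$K_{0}$ is always the function field of a quotient crystal of $X$, the smallest
one, and (S2) says that $X$ has no proper quotient. Passing to $K_{0}$ is the
analogue of passing from $\BB(\lambda)$ to $\BB(\lambda)_{\cl}$. An
automorphism of $X$ is the identity on $K_{0}$, so a simple crystal has no
nontrivial automorphism.
\end{rem}

\section{The Lax operator of a regular geometric crystal.}
\label{sec:lax}

\subsection{Main result.}

Let $X$ be a geometric crystal and $K=\BC(X)$. A Lax operator for $X$ is an
element $b \in B(K)$ such that
\begin{equation} \label{eq:lax}
\gamma_{i}(b)=\gamma_{i} \quad \text{and} \quad
b^{-1}(E_{i}-\xi_{i})\,b=\nabla_{i} \qquad \text{for all $i \in I$}.
\end{equation}
Here all terms are operators on $\ha{L}_{K}$. The second equation can also be
written as $\xi_{i}(b)=E_{i}b-\gamma_{i}^{-1}bE_{i}$. Integrating it along the
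flow of $\xi_{i}$, we get
\begin{equation} \label{eq:int}
b(e_{i}^{c}(x))=x_{i}\Bigl(\frac{c-1}{\ve_{i}(x)}\Bigr)\,b(x)\,
 x_{i}\Bigl(\frac{c^{-1}-1}{\ve_{i}(x)\gamma_{i}(x)}\Bigr).
\end{equation}
In particular, the simple reflections $x \mapsto e_{i}^{1/\gamma_{i}(x)}(x)$
act on $b$ by conjugation.

Let $\CG$ be the group of $\BC$-linear automorphisms of the Lie algebra $\Fl$
that are semilinear with respect to some substitution $z \mapsto qz+a$, with
$q \in \BC^{\times}$ and $a \in \BC$. It contains $T$ and $G(\BC(u))^{\sigma}$.
Put $B^{\rat}=\CG \cap B(\BC)$, and $\CO_{g}=UgU/U$ for $g \in \CG$.

\begin{thm} \label{thm:lax}
{\rm (1)} A regular geometric crystal $X$ has exactly one Lax operator $b$, and
$\ve_{i}(b)=\ve_{i}$ for all $i \in I$.

\noindent {\rm (2)} This operator is rational: $b(\Fl_{K})=\Fl_{K}$ and
$\vp_{b}=qz+a$, where $q,a \in K$ are killed by all the $\xi_{i}$.

\noindent {\rm (3)} Let $g \in B^{\rat}$, with $\ve_{i}(g) \ne 0$ for all
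$i \in I$. Then $\CO_{g}$ is a simple regular geometric crystal, unipotent on
every $J \subsetneq I$. Every simple regular geometric crystal is isomorphic to
such an $\CO_{g}$, and it determines the double coset $UgU$.
\end{thm}

\subsection{Two lemmas on the Lie algebra $\Fn$.}

\begin{lem} \label{lem:codim}
Let $K \supset \BC$ be a field. Every $K$-subalgebra $\Fs \subset \Fn_{K}$ of
finite codimension contains $f\Fn_{K}$ for some nonzero $f \in K[z]$.
\end{lem}

\begin{proof}
The kernel $\Fs_{1}$ of the action of $\Fs$ on $\Fn_{K}/\Fs$ has finite
codimension in $\Fn_{K}$. So it meets $K[z]x$ nontrivially for each nonzero
$x \in \Fn_{K}$, and hence spans $\Fl_{K}$ over $K(z)$. Now
$[\Fs_{1},\Fn_{K}]$ is a $K[z]$-submodule of $\Fn_{K}$ contained in $\Fs$. It
has full rank, because $[\Fl_{K},\Fl_{K}]=\Fl_{K}$.
\end{proof}

The next lemma is false with $L$ in place of $\Fd$. This is the reason for
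including vector fields in the group $B$.

\begin{lem} \label{lem:coh}
Let $l \in \BZ$. Every $1$-cocycle $\Fn \to \Fd$ that is homogeneous of degree
$-l$ has the form $x \mapsto [x,Y]$ for a unique $Y \in \Fd_{-l}$.
\end{lem}

\begin{proof}
The action of $\Fn$ on $\Fd$ is $\BC[z,z^{-1}]$-linear. The quotient
$V=\Fd/(z-1)\Fd$ is $\BZ/m\BZ$-graded, and each $\Fd_{j}$ maps isomorphically
onto its component of degree $j$. So it is enough to prove
$H^{0}(\Fn,V)=H^{1}(\Fn,V)=0$. Evaluation at $u=1$ identifies $V$ with
$\Fa \oplus \BC\partial$, on which $x \in \Fn$ acts by
\begin{equation*}
x \cdot y=[x(1),y] \quad (y \in \Fa), \qquad
x \cdot \partial=-\frac{dx}{du}(1).
\end{equation*}
These formulas show that $H^{0}(\Fn,V)=0$.

Let $A:\Fn \to V$ be a cocycle. The elements that act by zero on $V$ and are
killed by $A$ form a subalgebra of finite codimension. By
Lemma~\ref{lem:codim}, $A$ factors through $\Fn/f\Fn$, where we may take
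$f=(z-1)^{e}f_{1}$ with $e \ge 2$ and $f_{1}(1) \ne 0$. With $s=u-1$, we have
\begin{equation*}
\Fn/f\Fn=\Fa[s]/(s^{e}) \times \Fn/f_{1}\Fn.
\end{equation*}
The second factor acts by zero and commutes with the first. So $A$ maps it to
invariant vectors, that is, to $0$. By Whitehead's lemma we may subtract a
coboundary and assume $A(\Fa)=0$. Then $A$ is $\Fa$-equivariant, so
$A(ys^{j})=c_{j}y$ for $y \in \Fa$, with scalars $c_{j}$. Since $s\Fa[s]$ kills
$\Fa \subset V$, the cocycle vanishes on the derived algebra of $s\Fa[s]$. Thus
$c_{j}=0$ for $j \ge 2$, and $A$ is the coboundary of $-c_{1}\partial$.
\end{proof}

\subsection{Existence and uniqueness of the Lax operator.}

\begin{prop} \label{prop:formal}
Let $K \supset \BC$ be a field with $\BC$-derivations $\xi_{i}$, and let
$\gamma_{i} \in K^{\times}$ and $\ve_{i} \in K$ satisfy \eqref{eq:xi}. Assume
that the $\nabla_{i}=\gamma_{i}^{-1}E_{i}-\xi_{i}$ satisfy the Serre relations.
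Then \eqref{eq:lax} has a unique solution $b \in B(K)$, and
$\ve_{i}(b)=\ve_{i}$.
\end{prop}

\begin{proof}
Put $\gamma=(\gamma_{i}) \in T(K)$. By \eqref{eq:xi},
\begin{equation*}
\nabla_{i}^{\prime}:=\gamma\nabla_{i}\gamma^{-1}=E_{i}-\xi_{i}+\ve_{i}H_{i}.
\end{equation*}
Writing $b=\nu\gamma$, we must find $\nu \in \exp(\ha{\Fd}_{K})_{<0}$ with
$\nu\nabla_{i}^{\prime}\nu^{-1}=E_{i}-\xi_{i}$. Projection to $\Der_{\BC}(K)$
shows that the $-\xi_{i}$ satisfy the Serre relations; hence so do the
$E_{i}-\xi_{i}$.

Let $l \ge 1$, and suppose that we have $\nu_{l}$ with
\begin{equation} \label{eq:step}
\nu_{l}\nabla_{i}^{\prime}\nu_{l}^{-1}=E_{i}-\xi_{i}+A_{i}
 +(\text{terms of degree} \le -l), \qquad A_{i} \in (\Fd_{1-l})_{K}.
\end{equation}
For $l=1$ we take $\nu_{1}=1$. Substitute \eqref{eq:step} into a Serre relation
with $d$ letters, and expand. The terms involving only the $E_{i}-\xi_{i}$ add
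up to zero. The other terms lie in $\ha{\Fd}_{K}$ and have degree at most
$d-l$. Since the $\xi_{i}$ preserve degrees and $\deg A_{i} \le 0$, the terms
of degree $d-l$ are those with one letter $A$ and $d-1$ letters $E$. Their sum
must vanish. This says that $E_{i} \mapsto A_{i}$ extends to a $1$-cocycle
$\Fn \to \Fd_{K}$ of degree $-l$. By Lemma~\ref{lem:coh}, $A_{i}=[E_{i},Y]$ for
some $Y \in (\Fd_{-l})_{K}$. Then $\nu_{l+1}=\exp(Y)\nu_{l}$ satisfies
\eqref{eq:step} for $l+1$. The $\nu_{l}$ converge to a solution $\nu$.

The ratio $\exp(Y)$ of two solutions commutes with all the $E_{i}-\xi_{i}$. The
top degree component of $Y$ then commutes with all the $E_{i}$, so $Y=0$ by the
uniqueness in Lemma~\ref{lem:coh}. Finally, the terms of degree $0$ in
$\nu^{-1}(E_{i}-\xi_{i})\nu=\nabla_{i}^{\prime}$ give
$\ve_{i}(b)H_{i}=\ve_{i}H_{i}$.
\end{proof}

\begin{cor} \label{cor:field}
For a regular geometric crystal, the coefficients of the Lax operator generate
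the field $K_{0}$ of {\rm (S2)} over $\BC$.
\end{cor}

\begin{proof}
Proposition~\ref{prop:formal}, applied to $K_{0}$ and to $\BC(X)$, shows that
they lie in $K_{0}$. The field that they generate contains the $\gamma_{i}$ and
$\ve_{i}$, and is stable under the $\xi_{i}$ by \eqref{eq:lax}.
\end{proof}

\subsection{Rationality of the Lax operator.}

Let $X$ be regular, with function field $K$ and Lax operator $b$. The
assignment $E_{i} \mapsto \nabla_{i}$ extends to a homomorphism on $\Fn$, which
we write as $y \mapsto \Psi(y)-\xi_{y}$ with $\Psi(y) \in \Fn_{K}$ and
$\xi_{y} \in \Der_{\BC}(K)$. By \eqref{eq:lax}, it coincides with the
homomorphism $y \mapsto b^{-1}(y-\xi_{y})b$. Hence
\begin{equation} \label{eq:psi}
b^{-1}(y)-\Psi(y)=b^{-1}\xi_{y}(b) \ \in\ (\ha{\Fd}_{K})_{\le 0}.
\end{equation}
We extend $\Psi$, $\xi$ and this identity $K$-linearly to $y \in \Fn_{K}$.

\begin{prop} \label{prop:rat}
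We have $b(\Fl_{K})=\Fl_{K}$ and $\vp_{b}=qz+a$, and there is a monic
$f \in K[z]$ such that
\begin{equation} \label{eq:bound}
f\Fn_{K} \subset b([\Fn,\Fn]_{K}) \subset b(\Fn_{K}) \subset f^{-1}\Fn_{K}.
\end{equation}
We can choose $f$ so that its coefficients, as well as $q$ and $a$, are killed
by all the $\xi_{i}$.
\end{prop}

\begin{proof}
By \eqref{eq:psi}, the subalgebra $\Fn_{K} \cap b(\Fn_{K})$ contains the kernel
of $y \mapsto \xi_{y}$. So its codimension in $\Fn_{K}$ is at most
$\dim_{K}\Der_{\BC}(K)=\dim X$. By Lemma~\ref{lem:codim},
$b^{-1}(f_{0}\Fn_{K}) \subset \Fn_{K}$ for some nonzero $f_{0} \in K[z]$.

Put $\psi=\vp_{b^{-1}}$ and $v=b^{-1}(f_{0}E_{i}) \ne 0$. Then
$\psi^{j}v=b^{-1}(z^{j}f_{0}E_{i}) \in \Fn_{K}$ for all $j \ge 0$. Hence $\psi$
is a rational function whose powers have a common denominator, that is, a
polynomial. As $\psi \in K^{\times}z+K[[z^{-1}]]$, it has degree one, and so
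does $\vp_{b}$. It follows that $b^{-1}(\Fl_{K}) \subset \Fl_{K}$, with equality
by comparison of dimensions over $K(z)$. By \eqref{eq:lax}, $\xi_{i}(b)b^{-1}$
is an inner derivation. It therefore commutes with multiplication by $z$, which
means that $\xi_{i}(\vp_{b})=0$.

The modules $\Fn_{K}$, $b(\Fn_{K})$ and $b([\Fn,\Fn]_{K})$ are $K[z]$-lattices
in $\Fl_{K}$. So the $f$ with $f\Fn_{K} \subset b([\Fn,\Fn]_{K})$ and
$f\,b(\Fn_{K}) \subset \Fn_{K}$ form a nonzero ideal of $K[z]$. All three
lattices are stable under $E_{i}-\xi_{i}=b\nabla_{i}b^{-1}$, and
$[E_{i}-\xi_{i},f]=-\xi_{i}(f)$. Hence the ideal is stable under $\xi_{i}$. Its
monic generator $f$ has $\deg \xi_{i}(f)<\deg f$, so $\xi_{i}(f)=0$.
\end{proof}

\subsection{The varieties $\CO_{g}$.}
\label{subsec:orbit}

To $g \in \CG$ we attach a marked lattice: the pair
$g[\Fn,\Fn] \subset g\Fn$, together with the basis of the quotient given by the
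$gE_{i}$. The marked lattice determines the coset $gU$. To see this, suppose
that $g$ has the same marked lattice as $1$. Then $g$ preserves the lower
central series $\bigoplus_{l \ge j}L_{l}$ of $\Fn$ and acts trivially on its
quotients. Since $z\Fn$ is a term of this series, $g$ is $\BC[z]$-linear. Its
$\BC[u,u^{-1}]$-linear extension preserves $\Fa[u]$ and is the identity modulo
$u$, so $g \in U$.

For a nonzero $f \in \BC[z]$, let $Y_{f}$ be the variety of pairs of nested
subspaces of $f^{-1}\Fn/f\Fn$ with a basis of their quotient indexed by $I$.
The group $U$ acts on $Y_{f}$ through the algebraic group
\begin{equation*}
U_{f}=\bigl\{g \in G\bigl(\BC[u]/(zf^{2})\bigr)^{\sigma} \mid g(0)=1\bigr\}.
\end{equation*}
By the Chinese remainder theorem, $U_{f}$ is the product of a unipotent group,
coming from $z=0$, and of jet groups $G(\BC[s]/(s^{e}))$, one for each nonzero
root of $f$. Thus it is connected. Its Lie algebra is a quotient of $\Fn$, so
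it is generated by the $x_{i}(s)$. For each $g \in \CG$ and suitable $f$, the
set $\CO_{g}$ is therefore a $U_{f}$-orbit in $Y_{f}$. In particular it is a
smooth irreducible variety.

\begin{lem} \label{lem:section}
Let $g \in B^{\rat}$. On a dense open subset $\Omega \subset \CO_{g}$, each
point $x$ is of the form $b(x)U$ for a unique $b(x) \in B^{\rat}$. This element
is obtained from $g$ by moves \eqref{eq:move}, and its coefficients are regular
functions on $\Omega$. If $\xi_{i}$ is the vector field of the action of
$x_{i}(s)$, and $\gamma_{i}=\gamma_{i}(b)$, $\ve_{i}=\ve_{i}(b)$, then the
hypotheses of Proposition~\ref{prop:formal} hold for $\BC(\CO_{g})$, and $b$ is
the solution of \eqref{eq:lax}.
\end{lem}

\begin{proof}
Choose a word for which the map
$(s_{1},\dots,s_{l}) \mapsto x_{i_{1}}(s_{1}) \cdots x_{i_{l}}(s_{l})gU$ to
$\CO_{g}$ is dominant. On a dense open subset of $\BC^{l}$, this map is smooth,
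and Lemma~\ref{lem:move} writes its value as $b(s)U$, where $b(s) \in B^{\rat}$
has regular coefficients. By \eqref{eq:BU}, $b(s)$ depends only on the coset.
So the coefficients descend to the image $\Omega$ of this open subset. The
action of $x_{i}(s)$ changes $b$ by the move \eqref{eq:move}. Differentiating,
we obtain \eqref{eq:xi} and \eqref{eq:lax}. The Serre relations for the
$\nabla_{i}$ follow as in Lemma~\ref{lem:uni}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lax}.}
\label{subsec:proof}

Parts (1) and (2) are contained in Propositions~\ref{prop:formal} and
\ref{prop:rat}. For part (3), let $g \in B^{\rat}$, and assume that no
$\ve_{i}$ vanishes identically on $\CO_{g}$. This is the case if all
$\ve_{i}(g) \ne 0$, because the moves \eqref{eq:move} are defined near $s=0$.
Put
\begin{equation*}
e_{i}^{c}(x)=x_{i}\bigl((c-1)/\ve_{i}(x)\bigr) \cdot x.
\end{equation*}
By Lemma~\ref{lem:move}, this is a rational $\BC^{\times}$-action with the
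required effect on $\gamma_{j}$ and $\ve_{i}$. Composing $b$ with the
projection $B \to B_{J}$ shows that $\CO_{g}$ is unipotent on each
$J \subsetneq I$; so the Verma relations hold. Regularity is part of
Lemma~\ref{lem:section}. Condition (S1) holds because the $x_{i}(s)$ generate a
transitive group. The coefficients of $b$ separate the points of $\Omega$, so
they generate $\BC(\CO_{g})$, and (S2) follows from Corollary~\ref{cor:field}.

Conversely, let $X$ be simple and regular, with Lax operator $b$. By (S1), the
$q$, $a$ and $f$ of Proposition~\ref{prop:rat} are defined over $\BC$. Solving
for the coefficients of $b$ degree by degree, we see that they are polynomials
in the $\gamma_{i}^{\pm 1}$ and in the finitely many coordinates of the
$f\,b(E_{i}) \in \Fn_{K}$. So $b(x) \in B^{\rat}$ is defined for $x$ in a dense
open subset of $X$. By \eqref{eq:bound}, we get a rational map
\begin{equation*}
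\pi:X \dashrightarrow Y_{f}, \qquad x \mapsto b(x)U.
\end{equation*}
It is generically injective by \eqref{eq:BU}, Corollary~\ref{cor:field} and
(S2), hence birational onto the closure of its image. By \eqref{eq:int}, it
turns the flow of $\xi_{i}$ into the action of $x_{i}(s)$. So this closure is
stable under $U_{f}$, and by (S1) it has no nonconstant invariant rational
function. By Rosenlicht's theorem, it contains a dense orbit. Therefore $\pi$
is an isomorphism of crystals from $X$ to $\CO_{g}$, where $g=b(x)$ for a
general $x$.

Finally, an isomorphism of crystals matches their Lax operators, by uniqueness.
Hence the double coset of a general value $b(x)$ depends only on the
isomorphism class of $X$. \qed

\section{Classification of decorated geometric crystals.}
\label{sec:dec}

\subsection{The crystals attached to Drinfeld polynomials.}

For $p \in \BC^{\times}$, let $\Gr_{p}=G(\BC((u-p)))/G(\BC[[u-p]])$. We view its
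points as the lattices $g\,\Fa[[u-p]]$. For a dominant coweight $\lambda$ of
$G$, let $\Gr_{p}^{\lambda}$ be the $G(\BC[[u-p]])$-orbit of $(u-p)^{\lambda}$.
We need three standard facts (see \cite{MV}).
\begin{itemize}
\item[(G1)] $\dim \Gr_{p}^{\lambda}=\langle 2\rho,\lambda \rangle$, where $2\rho$
is the sum of the positive roots of $\Fa$.
\item[(G2)] The closure of $\Gr_{p}^{\lambda}$ is projective, and its boundary
has codimension at least two.
\item[(G3)] The convolution map on
$\Gr_{p}^{\lambda}\,\ti{\times}\,\Gr_{p}^{\mu}$ restricts to an isomorphism from
a dense open subset, the preimage of $\Gr_{p}^{\lambda+\mu}$, onto
$\Gr_{p}^{\lambda+\mu}$.
\end{itemize}

Let $\ba{\sigma}$ be the diagram automorphism of $\Fa$, of order $k$, induced by
$\sigma$. Let $\CD$ be the monoid of finitely supported functions $D$ from
$\BC^{\times}$ to the dominant coweights such that
$D(\zeta p)=\ba{\sigma}D(p)$. For each node $r$ of the diagram of $\Fa$, with
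simple root $\beta_{r}$, define a polynomial $P_{r}$ by
\begin{equation*}
P_{r}(u^{h})=\prod_{p \in \BC^{\times}}(1-u/p)^{\langle \beta_{r},D(p)\rangle}.
\end{equation*}
This identifies $\CD$ with the monoid of Drinfeld polynomials, that is, of
tuples $(P_{r})$ with $P_{r}(0)=1$ and $P_{\ba{\sigma}r}(\zeta^{h}v)=P_{r}(v)$.
The last condition is empty for $k=1$. We call $D$ fundamental if it is
supported on one orbit of $\langle \zeta \rangle$ and its nonzero values are
fundamental coweights. These elements generate $\CD$ freely as a commutative
monoid. Put
\begin{equation*}
\Gr^{D}=\prod_{p \in \BC^{\times}/\langle \zeta \rangle}\Gr_{p}^{D(p)}.
\end{equation*}

Let $g=g_{1}t$ with $g_{1} \in G(\BC(u))^{\sigma}$ and $t \in T$. The completion
of $g\Fn$ at $z=p^{m}$ is the point $[g]_{p}=g_{1}\Fa[[u-p]]$ of $\Gr_{p}$. We
define the divisor $D_{g} \in \CD$ of $g$ by $[g]_{p} \in \Gr_{p}^{D_{g}(p)}$.
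Let $\ti{U}=\{g \in G(\BC[[u]])^{\sigma} \mid g(0)=1\}$.

\begin{lem} \label{lem:local}
For $g \in G(\BC(u))^{\sigma}T$, the map
$g^{\prime}U \mapsto \bigl(g^{\prime}\ti{U},\,([g^{\prime}]_{p})_{p}\bigr)$ is an
isomorphism
\begin{equation*}
\CO_{g} \ \stackrel{\sim}{\longrightarrow}\
 (\ti{U}g\ti{U}/\ti{U}) \times \Gr^{D_{g}}.
\end{equation*}
The double coset $UgU$ is determined by $\ti{U}g\ti{U}$ and $D_{g}$.
\end{lem}

\begin{proof}
A lattice is determined by its completions, and here the marking is determined
by the completion at $z=0$. So the map is injective on all of
$G(\BC(u))^{\sigma}T/U$. For sufficiently divisible $f$, the product
decomposition of $U_{f}$ in Section~\ref{subsec:orbit} shows that $U_{f}$ acts
transitively on the right-hand side. Both assertions follow.
\end{proof}

We now introduce the following subgroup of $B^{\rat}$:
\begin{equation*}
\CX=\bigl\{g \in G(\BC(u))^{\sigma} \mid
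 \text{$g$ is regular at $0$ and $\infty$},\ g(0) \in Z,\
 g(\infty) \in T_{0}\bigr\}.
\end{equation*}
It is stable under the moves \eqref{eq:move}. By \eqref{eq:BU}, an element
$g \in \CX$ is determined by the lattices $[g]_{p}$. By Lemma~\ref{lem:local},
$\CO_{g} \cong \Gr^{D_{g}}$ for $g \in \CX$.

\begin{prop} \label{prop:XD}
Let $D \in \CD$. There exists $g \in \CX$ with $D_{g}=D$, and the double coset
$UgU$ depends only on $D$. If $D \ne 0$, then no $\ve_{i}$ vanishes identically
on $\CO_{g}$.
\end{prop}

\begin{proof}
{\it Existence.} Let $S$ be the centralizer of $T_{0}$ in $G$, a $\sigma$-stable
maximal torus. Choose cocharacters $\mu_{p}$ of $S$ conjugate to $D(p)$, with
$\mu_{\zeta p}=\sigma\mu_{p}$. Then $g_{0}=\prod_{p}\mu_{p}(1-u/p)$ lies in
$G(\BC(u))^{\sigma}$, has divisor $D$, and has $g_{0}(0)=1$. Moreover,
\begin{equation*}
g_{0}=\prod_{p}\mu_{p}(1-p/u) \cdot \prod_{p}\mu_{p}(-u/p) \ \in\
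 B_{0} \cdot S(\BC[u,u^{-1}])^{\sigma}.
\end{equation*}
Let $\CW$ be the group generated by $S(\BC[u,u^{-1}])^{\sigma}$ and the elements
$\ba{s}_{i}=x_{i}(-1)y_{i}(1)x_{i}(-1)$. Each $w \in \CW$ permutes the real root
spaces of $L$, compatibly with $\alpha \mapsto -\alpha$. The number $\ell(w)$ of
positive real roots $\alpha$ with $w^{-1}\alpha<0$ is finite.

Suppose that $bw \in Ug_{0}U$, with $b \in B_{0}$ and $w \in \CW$, and that
$w^{-1}\alpha_{i}<0$. By Lemma~\ref{lem:move}, for general $s$ we have
$x_{i}(s)b \in B_{0}x_{i}(s^{\prime})$ with $s^{\prime} \ne 0$. In $SL_{2}$ one
checks that $x_{i}(s^{\prime}) \in B_{0}\,\ba{s}_{i}\,y_{i}(1/s^{\prime})$. Also
$w^{-1}y_{i}(1/s^{\prime})w \in U$. So $Ug_{0}U$ meets $B_{0}\ba{s}_{i}w$, and
$\ell(\ba{s}_{i}w)=\ell(w)-1$.

By induction, $Ug_{0}U$ meets $B_{0}w$ for some $w \in \CW$ with
$w^{-1}\alpha_{i}>0$ for all $i$. Then $w^{-1}$ does not lower degrees on $\Fn$,
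and does not raise degrees on $\bigoplus_{j<0}L_{j}$. So it preserves both
$\Fa[u]$ and $\Fa[u^{-1}]$, and is constant. By Lemma~\ref{lem:inv},
$w \in T_{0}Z$. Thus $g\tau \in Ug_{0}U$ for some $g \in B_{0}$ and $\tau \in Z$.
This $g$ is rational, has divisor $D$, and has $g(0)=\tau^{-1}$; so $g \in \CX$.

{\it Uniqueness.} Let $g,g^{\prime} \in \CX$ have divisor $D$. The open sets
given for $g$ and $g^{\prime}$ by Lemma~\ref{lem:section} meet in $\Gr^{D}$. At a
common point we get elements of $UgU \cap \CX$ and $Ug^{\prime}U \cap \CX$ with
the same lattices. These elements are equal.

{\it Nonvanishing.} Suppose that $\ve_{i_{0}}=0$ on $\CO_{g}$. Choose integers
$n_{j}$ such that $d_{i}:=\sum_{j}a_{ij}n_{j}>0$ for all $i \ne i_{0}$, and put
$\psi=\prod_{j}\gamma_{j}^{n_{j}}$. For every $i \in I$,
\begin{equation*}
\psi(x_{i}(s) \cdot x)=(1+s\ve_{i}(x))^{d_{i}}\,\psi(x)
\end{equation*}
is a polynomial in $s$. So a general orbit of $x_{i}(\BC)$ does not meet the
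polar divisor of $\psi$. This divisor is therefore stable under all the
$x_{i}(s)$, and hence empty. By (G2), a regular function on $\Gr^{D}$ is
constant. Thus $\psi$ is constant, and all the $\ve_{i}$ vanish. Then the
element $(\gamma_{i})$ of the torus solves \eqref{eq:lax}. By
Proposition~\ref{prop:formal} it equals $b$, and so $D=0$.
\end{proof}

We write $X_{D}=\CO_{g}$ for $g$ as in Proposition~\ref{prop:XD}, and call
$X_{D}$ fundamental if $D$ is. We identify a general point $x \in X_{D}$ with
the loop $b(x) \in \CX$.

\subsection{Classification theorem.}

\begin{thm} \label{thm:main}
Let $\Fg$ be an arbitrary affine Lie algebra.

\noindent {\rm (1)} For each nonzero $D \in \CD$, the variety $X_{D}$ is a simple
regular geometric crystal with a decoration. Its dimension is
$\sum_{p \in \BC^{\times}/\langle \zeta \rangle}\langle 2\rho,D(p)\rangle$.

\noindent {\rm (2)} Every simple regular geometric crystal that admits a
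decoration is isomorphic to $X_{D}$ for exactly one nonzero $D \in \CD$. In
particular, it has level zero: $\prod_{i}\gamma_{i}^{a_{i}}=1$.

\noindent {\rm (3)} For nonzero $D,D^{\prime} \in \CD$, multiplication of loops
is an isomorphism $X_{D} \times X_{D^{\prime}} \cong X_{D+D^{\prime}}$.
\end{thm}

\begin{proof}
(1) By Proposition~\ref{prop:XD}, Section~\ref{subsec:proof} and (G1), only the
decoration remains to be found. A loop $g \in \ti{U}Z$ can be written as
$g=\exp(A_{1}+A_{2}+\cdots)\,g(0)$ with $A_{j} \in L_{j}$. Put
$\Phi(g)=\chi(A_{1})$. Since $Z$ preserves $\chi$, the map $\Phi$ is a
homomorphism from $\ti{U}Z$ to $\BC$, and $\Phi(x_{i}(s))=s$. Applying it to
\eqref{eq:int} gives \eqref{eq:dec}.

(2) Let $X$ be simple and regular, with a decoration $\Phi$. By
Theorem~\ref{thm:lax}, we may assume that $X=\CO_{g}$, where $g=b(x_{0})$ for a
point $x_{0} \in \Omega$ at which $\Phi$ is regular. Write $\vp_{g}=qz+a$, and
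let $\Fs=\Fn \cap g\Fn$, a $\BC[z]$-lattice in $\Fl$. We prove $g \in \CX$ by
means of three claims.

\begin{claim} \label{c:chi}
We have $\chi(y)=\chi(g^{-1}y)$ for all $y \in \Fs$.
\end{claim}

Let $K=\BC(X)$. The maps $y \mapsto \chi(y)-\xi_{y}$ and
$y \mapsto \chi(\Psi(y))-\xi_{y}$ are homomorphisms from $\Fn$ to
$K \rtimes \Der_{\BC}(K)$. By \eqref{eq:dec}, $\xi_{i}\Phi=1-\gamma_{i}^{-1}$. So
the automorphism of $K \rtimes \Der_{\BC}(K)$ that fixes $K$ and sends $\xi$ to
$\xi+\xi(\Phi)$ carries the first homomorphism to the second on the generators
$E_{i}$, and hence everywhere. Thus
\begin{equation*}
\xi_{y}\Phi=\chi(y)-\chi(\Psi(y)) \qquad \text{for all $y \in \Fn$}.
\end{equation*}
Now let $y \in \Fs$. Since $[y,g\Fn] \subset g[\Fn,\Fn]$, the vector field
$\xi_{y}$ vanishes at the marked lattice $x_{0}$. Then \eqref{eq:psi} gives
$\Psi(y)(x_{0})=g^{-1}y$. Evaluating the displayed identity at $x_{0}$, we obtain
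Claim~\ref{c:chi}.

\medskip

We next complete at $z=0$. In $\ti{\Fl}=\Fa((u))^{\sigma}$, let $\ti{\Fn}$ and
$M$ be the closures of $\Fn$ and $g\Fn$. The closure of $\Fs$ is
$\ti{\Fn} \cap M$. With respect to $\langle\,,\rangle$, we have
$\ti{\Fn}^{\perp}=\ti{\Fb}:=\Fa[[u]]^{\sigma}$. Therefore
\begin{equation} \label{eq:perp}
\Fs^{\perp}=\ti{\Fb}+M^{\perp}.
\end{equation}

\begin{claim} \label{c:a}
We have $a=0$.
\end{claim}

Suppose that $a \ne 0$. The form $\chi$ vanishes on $z\Fs$, and
$\chi \circ g^{-1}$ vanishes on $g(z\Fn) \supset (qz+a)\Fs$. As $z$ and $qz+a$
are coprime, Claim~\ref{c:chi} gives $\chi(\Fs)=0$, that is,
$\Lambda \in \Fs^{\perp}$.

Up to a nonzero constant, the discriminant of the Killing form on the
$\BC[z]$-module $\Fn$ is a power of $z$. So on $g\Fn$ it is a power of $qz+a$,
which is a unit in $\BC[[z]]$. Hence $M^{\perp}=zM$. By \eqref{eq:perp}, there is
an element $y \in (\Lambda+\ti{\Fb}) \cap zM$. Since $M$ is a Lie subalgebra and
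a lattice, the eigenvalues of $\ad y$ are integral over $\BC[[z]]$. So
$\ad(uy)$, which preserves $\Fa[[u]]$, is nilpotent modulo $u$. But
$uy \equiv \ba{\Lambda}$ modulo $u$, and $\ba{\Lambda}$ is regular semisimple.
This contradiction establishes Claim~\ref{c:a}.

\medskip

By Claim~\ref{c:a}, we can write $g=g_{1}\rho_{r}$ with
$g_{1} \in B_{0} \cap G(\BC(u))^{\sigma}$ and $r \in \BC^{\times}$.

\begin{claim} \label{c:zero}
For any such factorization, $g_{1}$ is regular at $u=0$, and
$g_{1}(0)\ba{\Lambda}=r\ba{\Lambda}$.
\end{claim}

We have $\chi \circ g^{-1}=\langle r^{-1}g_{1}\Lambda,\cdot\,\rangle$ on $g\Fn$,
and $M^{\perp}=g_{1}\ti{\Fb}$. By Claim~\ref{c:chi} and \eqref{eq:perp}, there is
an element
\begin{equation*}
y \in (\Lambda+\ti{\Fb}) \cap g_{1}(r^{-1}\Lambda+\ti{\Fb}).
\end{equation*}
Then $uy$ lies in both $Q=\Fa[[u]]$ and $Q^{\prime}=g_{1}Q$, and its reductions in
$Q/uQ$ and $Q^{\prime}/uQ^{\prime}$ are regular semisimple. Let $\Fc$ be the
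centralizer of $\ba{\Lambda}$ in $\Fa$. Because
$\Fa=\Fc \oplus [\ba{\Lambda},\Fa]$, successive approximation conjugates $uy$ into
$\Fc[[u]]$ by an element of $G(\BC[[u]])$ congruent to $1$ modulo $u$. Hence the
centralizer $\Ft$ of $y$ in $\Fa((u))$ is a split Cartan subalgebra, and $Q$ is
spanned over $\BC[[u]]$ by a Chevalley basis adapted to $\Ft$. The same holds for
$Q^{\prime}$.

For a root $\beta$ of $\Ft$, let $Q_{\beta}$ and $Q^{\prime}_{\beta}$ be the
intersections of $Q$ and $Q^{\prime}$ with the root space. Write
$Q^{\prime}_{\beta}=u^{\nu(\beta)}Q_{\beta}$. The relations of a Chevalley basis
give $\nu(-\beta)=-\nu(\beta)$, and
$\nu(\beta+\beta^{\prime})=\nu(\beta)+\nu(\beta^{\prime})$ whenever
$\beta+\beta^{\prime}$ is a root. Reduction of $Q$ modulo $u$ identifies the
roots of $\Ft$ with those of $\Fc$. So $\nu$ is given by an element of $\Fc$.

The automorphism $x(u) \mapsto \sigma^{-1}x(\zeta u)$ of $\Fa((u))$ fixes $y$ and
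commutes with $g_{1}$. Thus it preserves $\Ft$, $Q$ and $Q^{\prime}$, and hence
$\nu$. It induces $\sigma^{-1}$ on $Q/uQ$. Therefore $\nu \in \Fc \cap \Fa_{0}$.
An element of $\Fa_{0}$ commuting with $\ba{\Lambda}$ is killed by every
$\alpha_{i}$, so $\nu=0$. As $Q$ and $Q^{\prime}$ are generated by their root
spaces, $Q=Q^{\prime}$. This means that $g_{1}$ is regular at $0$. Reducing $uy$
modulo $u$ now gives $\ba{\Lambda}=r^{-1}g_{1}(0)\ba{\Lambda}$, which is
Claim~\ref{c:zero}.

\medskip

Evaluating the invariant of Lemma~\ref{lem:inv} on the equality in
Claim~\ref{c:zero}, we find $r^{h}=1$. So $\rho_{r} \in T_{0}$, and we may take
$r=1$. Then Claim~\ref{c:zero} says that $g \in \CX$, and hence $X \cong X_{D}$
with $D=D_{g}$. We have $D \ne 0$, since $\dim X>0$. Finally, $D$ is determined
by $UgU$, and so by $X$.

(3) Let $b \in X_{D}$ and $b^{\prime} \in X_{D^{\prime}}$ be general. The pairs
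$([b]_{p},[bb^{\prime}]_{p})$ form a general point of the product of the
varieties $\Gr_{p}^{D(p)}\,\ti{\times}\,\Gr_{p}^{D^{\prime}(p)}$. By (G3), the loop
$bb^{\prime} \in \CX$ has divisor $D+D^{\prime}$, and it determines the $[b]_{p}$.
Hence it determines $b$ and $b^{\prime}$. So multiplication is a generically
injective rational map to $X_{D+D^{\prime}}$, and by (G1) it is birational. It
respects the crystal structures by the definition of the product.
\end{proof}

By (S1), the decoration of $X_{D}$ is unique up to an additive constant. The one
constructed above is additive under products.

\begin{cor} \label{cor:fact}
Every simple regular geometric crystal that admits a decoration is isomorphic to
a product of fundamental ones, and the factors are unique up to order. For any
two such crystals $X$ and $X^{\prime}$, there is exactly one isomorphism
$X \times X^{\prime} \to X^{\prime} \times X$, and these isomorphisms satisfy the
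Yang-Baxter equation.
\end{cor}

\begin{proof}
The monoid $\CD$ is free commutative on its fundamental elements, so
Theorem~\ref{thm:main} gives the factorization and the existence of the
isomorphisms. All the products are simple. By Remark~\ref{rem:simple}, there is
at most one isomorphism between any two of them. This gives both the uniqueness
and the Yang-Baxter equation.
\end{proof}

\begin{eg}
Let $\Fg$ be of type $A_{N-1}^{(1)}$, so that $G=PGL_{N}$. Take
$E_{i}=uE_{i,i+1}$ and $F_{i}=u^{-1}E_{i+1,i}$, where the matrix units are
indexed modulo $N$. The loops
\begin{equation*}
b=\mathrm{diag}(t_{1},\dots,t_{N})+\sum_{i \in I}F_{i}, \qquad
\text{with $t_{1} \cdots t_{N}$ fixed},
\end{equation*}
lie in $\CX$. Their determinant has simple zeros on one orbit of
$\langle \zeta \rangle$, so they form a fundamental crystal. Here
$\gamma_{i}=t_{i}/t_{i+1}$, $\ve_{i}=1/t_{i}$ and $\Phi=\sum_{i}t_{i}$, and
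$e_{i}^{c}$ sends $(t_{i},t_{i+1})$ to $(ct_{i},c^{-1}t_{i+1})$. Up to
conventions, this is the basic geometric crystal of \cite{KNO2} and \cite{LP}.
\end{eg}

\appendix

\section{Appendix.}

\subsection{Relation with Schubert cells and unipotent crystals.}

Here we make Theorem~\ref{thm:lax}\,(3) more explicit when no decoration is
assumed. For a reduced expression $w=s_{i_{1}} \cdots s_{i_{l}}$ in $W$, put
$\ba{w}=\ba{s}_{i_{1}} \cdots \ba{s}_{i_{l}}$. Let $B_{w}^{-} \subset B_{0}$ be the
set of products $Y_{i_{1}}(c_{1}) \cdots Y_{i_{l}}(c_{l})$, where
$Y_{i}(c)=x_{i}(c)\,\ba{s}_{i}\,x_{i}(c^{-1})$ and $c_{j} \in \BC^{\times}$. For
$t \in T$, the variety $B_{w}^{-}t$ is the geometric crystal on a Schubert cell
studied in \cite{BK1} and \cite{N}. In the products below we allow some $\ve_{i}$
to vanish on a factor, and $X_{0}$ is the point $\{1\}$.

We use the Bruhat decomposition (see \cite{T}) for the group
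$G(\BC((u)))^{\sigma}$. Its Iwahori subgroup $T_{0}\ti{U}$ has normalizer
$G^{\sigma}\ti{U}=ZT_{0}\ti{U}$, so the decomposition takes the form
\begin{equation} \label{eq:bruhat}
G(\BC((u)))^{\sigma}\,T=\bigsqcup_{\tau \in Z,\ w \in W,\ t \in T}
 \ti{U}\,\tau\,\ba{w}\,t\,\ti{U}.
\end{equation}
Moreover, $B_{w}^{-}$ maps birationally onto the cell $\ti{U}\ba{w}\ti{U}/\ti{U}$
(see \cite{N}).

\begin{prop} \label{prop:app}
Let $X$ be a simple regular geometric crystal, with Lax operator $b$ and
$\vp_{b}=qz+a$.

\noindent {\rm (1)} If $a=0$, then $X \cong X_{D} \times B_{w}^{-}t$ for unique
$D \in \CD$, $w \in W$ and $t \in T$.

\noindent {\rm (2)} We have $a=0$ if $\Fg$ is twisted, and also if $X$ is induced
from a unipotent crystal for the Kac-Moody group of $\Fg$.

\noindent {\rm (3)} If $\Fg$ is untwisted, then every $a \in \BC$ occurs.
\end{prop}

\begin{proof}
(1) We have $X \cong \CO_{g}$ with $g \in B^{\rat} \cap G(\BC(u))^{\sigma}T$. Put
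$D=D_{g}$, and let $(\tau,w,t)$ index the double coset of $g$ in
\eqref{eq:bruhat}. Take $g^{\prime} \in \CX$ with divisor $D$ and
$Y \in B_{w}^{-}$, and put $\tau^{\prime}=g^{\prime}(0)^{-1}\tau \in Z$. By
Lemma~\ref{lem:local}, $g^{\prime}\tau^{\prime}Yt \in UgU$. This element lies in
$B(\BC)\tau^{\prime}$, because $Z$ normalizes $B(\BC)$. Since $Z$ also normalizes
$U$, Lemma~\ref{lem:move} shows that a general point of $\CO_{g}$ lies in
$B(\BC)\tau^{\prime}U/U$. It lies in $B(\BC)U/U$ as well, so $\tau^{\prime}=1$ by
\eqref{eq:BU}.

Hence multiplication maps $X_{D} \times B_{w}^{-}t$ to $\CO_{g}$. In the
decomposition of Lemma~\ref{lem:local}, the component of $g^{\prime}Yt$ in
$\Gr^{D}$ is that of $g^{\prime}$. For fixed $g^{\prime}$, the other component
depends birationally on $Y$. So multiplication is an isomorphism of crystals. For
any product $X_{D} \times B_{w}^{-}t$, the product of the two loops is the Lax
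operator, and $(D,w,t)$ can be read off from its double coset. This gives the
uniqueness.

(2) A value of $b$ induces a semilinear isomorphism between the completions of
$\Fl$ at $z=0$ and at $z=-a/q$. If $a \ne 0$, the latter is the split Lie algebra
$\Fa((u-p))$. If $\Fg$ is twisted, the former is an outer form of $\Fa$, so this
is impossible. If $X$ is induced from a unipotent crystal, then, as in
Lemma~\ref{lem:uni}, the map to the negative Borel subgroup gives a Lax operator.
That operator has $\vp_{b} \in \BC(X)^{\times}z$, and the Lax operator is unique.

(3) For untwisted $\Fg$, we have $L \cong \Fa[z,z^{-1}]$ over $\BC[z,z^{-1}]$,
and the derivation $d/dz$ of the right-hand side belongs to $\Fd_{-m}$. The
element $g=\exp(a\,d/dz)\prod_{i \in I}y_{i}(1)$ lies in $B^{\rat}$. It has
$\vp_{g}=z+a$, and $\ve_{i}(g)=1$ for all $i$. By Theorem~\ref{thm:lax}\,(3),
$\CO_{g}$ is a crystal of the required kind.
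\end{proof}

{\small
\begin{thebibliography}{KOTY}

\bibitem[AK]{AK}
T. Akasaka and M. Kashiwara, Finite-dimensional representations of quantum
affine algebras, {\it Publ. Res. Inst. Math. Sci.} {\bf 33} (1997), 839--867.

\bibitem[BST]{BST}
J. Bandlow, A. Schilling and N. M. Thi\'ery, On the uniqueness of promotion
operators on tensor products of type $A$ crystals, arXiv:0806.3131.

\bibitem[BK1]{BK1}
A. Berenstein and D. Kazhdan, Geometric and unipotent crystals,
arXiv:math/9912105.

\bibitem[BK2]{BK2}
A. Berenstein and D. Kazhdan, Geometric and unipotent crystals II: From
unipotent bicrystals to crystal bases, arXiv:math/0601391.

\bibitem[EP]{EP}
C. Elliott and V. Pestun, Multiplicative Hitchin systems and supersymmetric
gauge theory, arXiv:1812.05516.

\bibitem[Fi]{Fi}
A. Fialowski, Cohomology of nilpotent subalgebras of affine Lie algebras,
{\it Proc. Amer. Math. Soc.} {\bf 122} (1994), 71--77.

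\bibitem[Fr]{Fr}
G. Frieden, Affine type $A$ geometric crystal on the Grassmannian,
arXiv:1706.02844.

\bibitem[GR]{GR}
B. H. Gross and M. Reeder, Arithmetic invariants of discrete Langlands
parameters, {\it Duke Math. J.} {\bf 154} (2010), 431--508.

\bibitem[HNY]{HNY}
J. Heinloth, B.-C. Ng\^o and Z. Yun, Kloosterman sheaves for reductive groups,
{\it Ann. of Math.} (2) {\bf 177} (2013), 241--310.

\bibitem[HM]{HM}
J. C. Hurtubise and E. Markman, Surfaces and the Sklyanin bracket,
arXiv:math/0107010.

\bibitem[Kac]{Kac}
V. G. Kac, ``Infinite Dimensional Lie Algebras'', 3rd Edition, Cambridge
University Press, 1990.

\bibitem[KMN]{KMN}
S.-J. Kang, M. Kashiwara, K. C. Misra, T. Miwa, T. Nakashima and
A. Nakayashiki, Affine crystals and vertex models,
{\it Internat. J. Modern Phys. A} {\bf 7}, Suppl.~1A (1992), 449--484.

\bibitem[Kas]{Kas}
M. Kashiwara, Level zero fundamental representations over quantized affine
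algebras and Demazure modules, {\it Publ. Res. Inst. Math. Sci.} {\bf 41}
(2005), 223--250.

\bibitem[KNO1]{KNO1}
M. Kashiwara, T. Nakashima and M. Okado, Affine geometric crystals and limit of
perfect crystals, arXiv:math/0512657.

\bibitem[KNO2]{KNO2}
M. Kashiwara, T. Nakashima and M. Okado, Tropical R maps and affine geometric
crystals, arXiv:0808.2411.

\bibitem[KOTY]{KOTY}
A. Kuniba, M. Okado, T. Takagi and Y. Yamada, Geometric crystal and tropical
$R$ for $D_{n}^{(1)}$, {\it Int. Math. Res. Not.} {\bf 2003}, no.~48,
2565--2620.

\bibitem[LP]{LP}
T. Lam and P. Pylyavskyy, Affine geometric crystals in unipotent loop groups,
arXiv:1004.2233.

\bibitem[MV]{MV}
I. Mirkovi\'c and K. Vilonen, Geometric Langlands duality and representations
of algebraic groups over commutative rings, {\it Ann. of Math.} (2) {\bf 166}
(2007), 95--143.

\bibitem[NS1]{NS1}
S. Naito and D. Sagaki, Crystal of Lakshmibai-Seshadri paths associated to an
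integral weight of level zero for an affine Lie algebra,
{\it Int. Math. Res. Not.} {\bf 2005}, no.~14, 815--840.

\bibitem[NS2]{NS2}
S. Naito and D. Sagaki, Crystal structure of the set of Lakshmibai-Seshadri
paths of a level-zero shape for an affine Lie algebra, arXiv preprint, October
2005.

\bibitem[N]{N}
T. Nakashima, Geometric crystals on Schubert varieties, arXiv:math/0303087.

\bibitem[O]{O}
M. Okado, Decoration functions for affine geometric crystals associated to
cominuscule representations, arXiv:2612.08517.

\bibitem[T]{T}
J. Tits, Reductive groups over local fields, {\it in} ``Automorphic Forms,
Representations and $L$-functions'', Proc. Sympos. Pure Math. Vol.~33, Part~1,
pp.~29--69, Amer. Math. Soc., 1979.

\end{thebibliography}
}

\end{document}
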